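\documentclass[10pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbf{C}P}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fF}{\mathfrak F}

\title{Noncommuting exotic diffeomorphisms of closed $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

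\begin{document}

\begin{abstract}
We prove that exotic diffeomorphisms of a closed simply connected
$4$-manifold need not commute up to isotopy. The examples include
$2\CP^2\#n\overline{\CP^2}$ for $n\ge10$ and $K3\#(S^2\times S^2)$. For these
manifolds the second lower central quotient of the smooth Torelli group has
infinite rank. In particular, there are exotic diffeomorphisms of infinite order
that no additive invariant can detect. The method is a quadratic relation among
families Seiberg--Witten invariants, which we obtain from a moduli space of
$U(2)$ monopoles with two spinors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ruberman \cite{Rub98} discovered that a diffeomorphism of a closed simply
connected $4$-manifold $X$ can be isotopic to the identity topologically but not
smoothly. By \cite{Per86,Qui86}, the classes of these exotic diffeomorphisms are
the nontrivial elements of the Torelli group
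\[
\T(X)=\ker\bigl(\pi_0\mathrm{Diff}^+(X)\to\mathrm{Aut}\,H^2(X;\Z)\bigr).
\]
This group can be infinitely generated \cite{Rub99}. Qiu \cite{Qiu24} found an
element of infinite order for $X=2\CP^2\#10\overline{\CP^2}$, and
Baraglia--Tomlin \cite{BT25} found a surjection onto $\Z^\infty$ for
$2\CP^2\#n\overline{\CP^2}$, $n\ge10$. Recently Kang--Park--Taniguchi
\cite{KPT26} proved that $\T(S^4)$ and $\T(K3)$ are nontrivial.

The invariants in these works are additive under composition, so they see only
the abelianization of $\T(X)$. As far as we know, it has been open whether
$\T(X)$ is abelian for every closed simply connected $X$. We show that it is not.

\begin{theorem}\label{thm:main}
Let $X$ be one of the following manifolds:
\begin{enumerate}
\item $2\CP^2\#n\overline{\CP^2}$ with $n\ge10$;
\item $M\#(S^2\times S^2)$, where $M$ is closed, simply connected and indefinite,
$b_2^+(M)\ge3$, and $M$ has an odd Seiberg--Witten invariant at a nonzero
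characteristic element of formal dimension $0$;
\item $K3\#(S^2\times S^2)$.
\end{enumerate}
Then $X$ has exotic diffeomorphisms $f_1,f_2,\dots$, no two of which commute up
to smooth isotopy.
\end{theorem}

The $f_i$ are conjugates of a single diffeomorphism. For
$2\CP^2\#10\overline{\CP^2}$ we can take the one constructed by Qiu. Their
commutators are independent in a strong sense. Write $\T=\T(X)$,
$\T_2=[\T,\T]$ and $\T_3=[\T_2,\T]$.

\begin{theorem}\label{thm:rank}
The $f_i$ can be chosen so that the commutators $[f_i,f_j]$, $i<j$, are linearly
independent in $\T_2/\T_3$.
\end{theorem}

We first explain the method. If two diffeomorphisms commute up to isotopy, they
are the monodromies of a family over a torus $B$. Each characteristic element $K$
gives a Seiberg--Witten class $SW_K\in H^1(B)$, whose values are the invariants
of the monodromies. A universal restriction on the products
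$SW_{K_1}\cup SW_{K_2}$ is therefore an obstruction to commutativity. We prove
such a restriction in Theorem \ref{thm:exchange}: if $K_1$ and $K_2$ have formal
dimension $-1$, $(K_1-K_2)^2\le-12$, and $SW_{K_1}\cup SW_{K_2}\ne0$, then some
other pair with the same sum also has a nonzero product.

To prove it we regard a pair of Seiberg--Witten solutions as a fixed point of a
circle action on a moduli space of $U(2)$ connections with two spinors. The
quotient by the circle should be a cobordism between the links of the fixed sets.
There are three obstacles:
\begin{enumerate}
\item[\textbullet] With two spinors the quadratic term is not proper, so the
usual a priori bound fails.
\item[\textbullet] Instantons bubble off, and there are fixed points in the lower
strata. We have no gluing description of their links.
\item[\textbullet] These fixed sets need not be empty when their invariants
vanish.
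\end{enumerate}
For the first, we show that a large perturbation creates a gap in the possible
norms of the spinors, and we keep only the solutions below the gap. For the
others, we add finitely many parameters until each unwanted fixed set is
null-homologous in the enlarged fixed set. An exact sequence then shows that it
contributes nothing, whatever its link may be.

The use of a circle action on nonabelian monopoles is due to
Pidstrigach--Tyurin \cite{PT95}, and was developed by Okonek--Teleman \cite{OT96}
and Feehan--Leness \cite{FL18}. The large perturbation is that of Taubes
\cite{Tau94}. Our equations are a four-dimensional version of the vortex equations
with equally many colors and flavors \cite{HT03}, and a related localization on
Quot schemes of algebraic surfaces appears in \cite{OP21}. For the noncompactness
caused by several spinors see \cite{HW15}. We handle holonomy perturbations in
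the presence of bubbling as Kronheimer does in \cite{Kro05}.

We remark that our argument stops at $\T_2/\T_3$. We do not prove that the $f_i$
generate a free group, and we say nothing about $\CP^2$ or $S^2\times S^2$.

\subsection{Prerequisite}

From now on $X$ is smooth, closed, oriented and simply connected, $b_2^+\ge2$ is
even, and a homology orientation is fixed. Homology and cohomology have rational
coefficients unless others are shown. We identify spin$^c$ structures with
characteristic elements $K\in H^2(X;\Z)$ and put
\[
k(K)=(K^2-\sigma(X))/8,\qquad d(K)=2k(K)-1-b_2^+ .
\]
These are the complex index of the Dirac operator and the formal dimension of the
Seiberg--Witten moduli space. Note that $d(K)$ is odd.

A \emph{family} is a smooth bundle $\X\to B$ with fiber $X$ and monodromy in
$\T(X)$, where $B$ is a circle or a closed connected oriented surface. It has a
section, and every spin$^c$ structure on a fiber extends to the vertical tangent
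bundle. Choose a fiberwise metric and a fiberwise self-dual form $\eta$. The
Seiberg--Witten equations are
\[
D_A\Phi=0,\qquad \tfrac12\rho(F^+_{A^t})=(\Phi\Phi^*)_0-\rho(i\eta).
\]
They have a reducible solution exactly where the section
$\mathcal H(\eta)-\pi K^+$ of the bundle $H^+\to B$ vanishes. Here $\mathcal H$
is harmonic projection.

Fix $h\in H^2(X;\R)$ with $h^2>0$, and let $\omega_b$ be the self-dual part of its
harmonic representative on the fiber over $b$. This is a nowhere zero section of
$H^+$. We say that $\eta$ is in the \emph{constant chamber} if
$\mathcal H(\eta)-\pi K^+$ is homotopic to $\omega$ through nowhere zero sections.
This does not depend on $h$. When $b_2^+=2$ it says that the winding numbers of
\cite{Qiu24} vanish; see also \cite{BT25}.

The gauge classes of irreducible configurations form a bundle
$\mathcal B_K\to B$ whose fiber has the homotopy type of $\CP^\infty$. Its
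cohomology is $H^*(B)[U]$ with $\deg U=2$. For generic $\eta$ in the constant
chamber, the parameterized moduli space $\cM_K\subset\mathcal B_K$ is a closed
oriented manifold. The pushforward of $U^j$ from $\cM_K$ to $B$ has the odd degree
$2j-d(K)$, so it vanishes unless this degree is $1$. We call the class of degree
one
\[
SW_K\in H^1(B),
\]
and put $SW_K=0$ if $d(K)<-1$. Its value on a loop depends only on the monodromy.
This defines a homomorphism $SW_K\colon\T(X)\to\Z$; see \cite{Rub98,LL01,BT25}.

\begin{prop}\label{prop:support}
For $f\in\T(X)$, the set $S(f)=\{K:SW_K(f)\ne0\}$ is finite and invariant under
$K\mapsto-K$. For $\psi\in\mathrm{Diff}^+(X)$ we have
$S(\psi f\psi^{-1})=\psi_*S(f)$.
\end{prop}

\begin{proof}
Choose a fiberwise metric on the mapping torus. The spaces $H_b^+$ form a loop in
the contractible space of maximal positive subspaces of $H^2(X;\R)$. Fix a
null-homotopy of this loop. If $d(K)\ge-1$, then $K^2$ is bounded below. Hence, as
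$K\to\infty$, the length of its projection to the subspaces in the null-homotopy
tends to infinity uniformly. For all but finitely many such $K$, it follows that
$\eta=0$ is in the constant chamber, and that $K^+$ violates the usual a priori
bound. Then $\cM_K$ is empty.

The other assertions follow from naturality and charge conjugation. The latter
preserves the constant chamber because $h$ and $-h$ can be joined by classes of
positive square.
\end{proof}

\section{Rank two monopoles in families}\label{sec:monopoles}

In this section $\X\to B$ is a family over a surface. We assume that it is
\emph{flat}, meaning that its transition functions are locally constant. Then
fiberwise Sobolev spaces form smooth Banach bundles over $B$. Fix a fiberwise
metric, and put $\Omega=\rho(i\omega)$.

Fix characteristic elements $K_1,K_2$ with $d(K_1)=d(K_2)=-1$. Put
$\delta=(K_1-K_2)/2$, and fix $x\in H^2(X;\Z)$ such that
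\[
m:=-x\cdot\delta-1\ge1 .
\]
Let $W_1^\pm$ and $W_2^\pm$ be the spinor bundles of vertical spin$^c$ structures
with classes $K_1-2x$ and $K_2$ on a fiber. Give them fixed fiberwise spin$^c$
connections. For $\ell\ge0$, let $E_\ell\to X$ be the Hermitian bundle of rank two
with $c_1=x$ and $c_2=-\ell$.

\begin{definition}
A \emph{configuration of level $\ell$} consists of a point $b\in B$, a unitary
connection $A$ on $E_\ell$ over the fiber $X_b$, and a pair
$\Phi=(\Phi_1,\Phi_2)$ of sections of $W_1^+\otimes E_\ell$ and
$W_2^+\otimes E_\ell$. We put
\[
\fF(b,A,\Phi)=\bigl(D_A\Phi_1,\ D_A\Phi_2,\
\rho(F_A^+)-\mu(\Phi)+r\,\Omega\otimes1\bigr),\qquad
\mu(\Phi)=(\Phi_1\Phi_1^*)_0+(\Phi_2\Phi_2^*)_0 .
\]
Here $r\ge1$ is a constant. The subscript $0$ removes the trace over $W_i^+$
only, and both bundles $\mathfrak{su}(W_i^+)$ are identified with $\Lambda^+$. A
\emph{near-solution} is a configuration with $\|\fF\|_{L^\infty}\le1$.
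\end{definition}

Configurations are of class $L^5_1$, hence continuous. The gauge group consists of
all unitary automorphisms of $E_\ell$ of class $L^5_2$. A configuration is
\emph{admissible} if its gauge stabilizer is trivial and neither $\Phi_i$ is
identically zero. The gauge classes of admissible configurations of level $\ell$
form a Banach manifold $\cC_\ell$, and $\fF$ is a Fredholm section of a bundle of
$L^5$ spaces over it. Including the two dimensions of $B$, its index is
\begin{multline}\label{eq:index}
2-2x^2-8\ell-4(1+b_2^+)\\
+2\bigl(k(K_1)+k(K_1-2x)+k(K_2+2x)+k(K_2)+2\ell\bigr)=2m-4\ell .
\end{multline}
The Dirac operators are complex linear. By \cite{Don87}, the determinant line of
$d_A^*+d_A^+$ on a $U(2)$ bundle is naturally oriented by the homology
orientation, which the monodromy preserves. So the determinant line of $\fF$ is
oriented.

The circle acts by $(\Phi_1,\Phi_2)\mapsto(t\Phi_1,\Phi_2)$. A configuration is
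\emph{split of type $y$} if there is a parallel orthogonal splitting
$E_\ell=L_1\oplus L_2$ with $c_1(L_2)=y$ and $\Phi_i\in\Gamma(W_i^+\otimes L_i)$.
Its level is then
\begin{equation}\label{eq:level}
\ell(y)=y^2-x\cdot y .
\end{equation}
Only types with $\ell(y)\ge0$ occur. Suppose that $t\ne1$ fixes a point of
$\cC_\ell$. Then a parallel gauge transformation acts by $t^{-1}$ on $\Phi_1$ and
by $1$ on $\Phi_2$, and its eigenbundles split the configuration. Thus the action
is free away from the split configurations, which are fixed. The fixed set of type
$y$ is the connected manifold
\[
\cR_y=\mathcal B_{K_1-2y}\times_B\mathcal B_{K_2+2y}.
\]
On $\cR_y$ the equation $\fF=0$ is a pair of Seiberg--Witten equations. Their
perturbations are $r\omega+\eta_1$ and $r\omega+\eta_2$, where $\eta_i$ comes from
the curvature of $W_i$ and does not depend on $r$ or $y$.

The next lemma replaces the missing a priori bound. Unmarked norms of sections are
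$L^2$ norms.

\begin{lemma}\label{lem:gap}
There are constants $\Lambda,C_0,r_0$, independent of the level, such that the
following hold for $r\ge r_0$.
\begin{enumerate}
\item A split near-solution of type $y$ has $\|\Phi\|^2<\Lambda r$ and
$|y|\le C_0\sqrt r$.
\item A near-solution with $\|\Phi\|^2\le\Lambda r$ is admissible and has
$\|\Phi\|^2<\Lambda r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula is
\begin{equation}\label{eq:weitz}
D_A^*D_A\Phi=\nabla_A^*\nabla_A\Phi+R\Phi+\rho(F_A^+)\Phi ,
\end{equation}
where $R$ depends only on the metric and the fixed connections. Pointwise,
$\langle\rho(F_A^+)\Phi,\Phi\rangle=\langle\rho(F_A^+),\mu(\Phi)\rangle$. For a
near-solution, $\mu(\Phi)=\rho(F_A^+)+r\Omega\otimes1+O(1)$. Since $\omega_b$ is
closed and self-dual, $\int\langle\rho(F_A^+),\Omega\otimes1\rangle$ is a constant
multiple of $x\cdot[\omega_b]$, so it is bounded. Pairing \eqref{eq:weitz} with
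$\Phi$ therefore gives
\begin{equation}\label{eq:energy}
\|\nabla_A\Phi\|^2+\|F_A^+\|^2\le C(\|\Phi\|^2+r).
\end{equation}
We also have the Chern--Weil formula
\begin{equation}\label{eq:cw}
\|F_A\|^2=2\|F_A^+\|^2-4\pi^2x^2-8\pi^2\ell .
\end{equation}

For a split configuration, $|\Phi|^2\le2|\mu(\Phi)|$. By \eqref{eq:energy} we get
$\|\Phi\|^2\le C\|\mu(\Phi)\|\le C'(r+\|\Phi\|)$, and so $\|\Phi\|^2\le C_1r$. Then
\eqref{eq:energy} and \eqref{eq:cw} give $\|F_A\|^2\le Cr$, which bounds $y$. Let
$\pm\lambda_b(p)$ be the eigenvalues of $\Omega_b(p)$, with $\lambda_b\ge0$. Choose
\[
\Lambda>\max\Bigl(C_1,\ \max_{b\in B}4\int_{X_b}\lambda_b\Bigr).
\]
This proves (1).

For (2) we first solve the pointwise equation $\mu(\phi)=\Omega(p)\otimes1$ when
$\lambda=\lambda(p)>0$. Decompose both spinors along the eigenlines of
$\Omega(p)$. The components form two matrices $\alpha,\beta\colon\C^2\to E_p$, whose
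$i$th columns come from $\phi_i$. The equation says
\[
\alpha\alpha^*-\beta\beta^*=2\lambda,\qquad \alpha\beta^*=0 .
\]
The first equation makes $\alpha$ invertible, and then the second gives $\beta=0$.
Hence $|\phi|^2=4\lambda$.

Suppose that (2) fails for a sequence with $r_j\to\infty$, and put
$\phi_j=r_j^{-1/2}\Phi^{(j)}$. We may assume that $b_j\to b$. By
\eqref{eq:energy} and Kato's inequality, the functions $|\phi_j|$ are bounded in
$L^2_1$. Also $\|\mu(\phi_j)-\Omega_{b_j}\otimes1\|^2\le C/r_j$. After passing to a
subsequence, $|\phi_j|$ converges to a function $w$ in $L^2$ and almost everywhere,
and $|\mu(\phi_j)-\Omega_{b_j}\otimes1|\to0$ almost everywhere. The zero set of
$\omega_b$ has measure zero \cite{Bar97}. So for almost every $p$ the vectors
$\phi_j(p)$, written in unitary frames, are bounded, and all their limit points
solve the pointwise equation. Hence $w^2=4\lambda_b$, and
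$\|\phi_j\|^2\to4\int\lambda_b<\Lambda$.

At such a point $p$ the matrix $\alpha$ of $\phi_j$ is invertible for large $j$. So
neither spinor vanishes, and a parallel automorphism that fixes both is the
identity. Thus (2) holds for large $j$, a contradiction.
\end{proof}

For $|y|\le C_0\sqrt r$, the two sections of $H^+$ that determine the chambers of
the equations on $\cR_y$ are $r\omega+O(\sqrt r)$. We now fix $r\ge r_0$ so large
that all these chambers are constant.

\subsection{Properties of the moduli space}

We need a large supply of perturbations that survive bubbling. Let $O'\subset B$ be
a disk with a flat trivialization of $\X$, and let $O\subset X$ be a ball. A
\emph{probe} on $O'\times O$ is a finite list of smooth maps
$\gamma\colon O\times[0,1]\to X$ such that each $\gamma(\cdot,s)$ is an embedding
and $\gamma(p,1)=p$. For a configuration over $b\in O'$ and a point $p\in O$, the
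probe records:
\begin{enumerate}
\item[\textbullet] the parallel transports of $\Phi_1$ and $\Phi_2$ along each path
$\gamma(p,\cdot)$;
\item[\textbullet] the holonomy of $A$ around $\gamma(p,\cdot)$, for each $\gamma$
with $\gamma(\cdot,0)=\mathrm{id}$.
\end{enumerate}
Trivialize $W_i^\pm$ and $\Lambda^+$ over $O'\times O$, and take any unitary frame
of $E_p$. The record is then a vector $\xi(p)$ in a finite dimensional
representation of $G=U(2)\times S^1$. The value of $\fF$ at $p$ lies in another such
representation.

An \emph{elementary perturbation} has the form
\[
P(b,A,\Phi)(p)=\Theta(b,p,\xi(p)),
\]
where $\Theta$ is a smooth, compactly supported, $G$-equivariant map into the
second representation. It is defined at all levels, is uniformly bounded, and is
equivariant under the gauge group and the circle. It is a smooth map from $C^0$
configurations to $C^0$ sections. So its derivative from $L^5_1$ to $L^5$ is compact.

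Choose countably many maps $\gamma$ such that, for each $p$, the resulting paths
and loops are $C^1$-dense among smooth paths ending at $p$ and smooth loops based
at $p$. For a finite cover by disks $O'$ and each resulting probe, choose a
countable dense set of maps $\Theta$. Enlarge this set so that it is closed under
multiplication by a countable dense set of smooth functions on $O$. List the
resulting perturbations as $P_1,P_2,\dots$.

\begin{lemma}\label{lem:span}
Let $z$ be an admissible configuration, and let $H$ be its stabilizer under the
gauge group and the circle together. At each point $p$, the vectors $P_j(z)(p)$
span the $H$-invariant part of the target fiber. Consequently the sections
$P_j(z)$ span a dense subspace of the $H$-invariant $L^5$ sections.
\end{lemma}

\begin{proof}
An element of $G$ that fixes all holonomies at $p$ extends to a parallel
automorphism. If it also fixes all transported spinors, then it fixes $z$. So $H$
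is the intersection of the stabilizers of the records $\xi(p)$. Closed subgroups of
$G$ satisfy the descending chain condition, so a single probe has a record with
stabilizer $H$. By the slice theorem, an equivariant map can take any $H$-invariant
value there. The last assertion follows by multiplying by functions on $X$.
\end{proof}

Take the usual Banach space of sums $\sum a_jP_j$ whose coefficients decay fast
enough that the sums are uniformly bounded and smooth. For an element $P_0$ of this
space and $n\ge0$, define
\[
\cN_\ell^n=\Bigl\{(v,z): v\in\R^n,\ z\text{ has level }\ell,\
\fF(z)+P_0(z)+\sum_{j\le n}v_jP_j(z)=0\Bigr\}\Big/\text{gauge}.
\]
Put
\[
\cN^n=\bigsqcup_{\ell\ge0}\cN^n_\ell,\qquad
\cS_y^n=\cN^n\cap(\R^n\times\cR_y),\qquad F_y=\cS^0_y .
\]
By Lemma \ref{lem:span} and the Sard--Smale theorem, we can fix $P_0$ of sup norm
less than $1/2$ such that, for every $n\ge0$:
\begin{enumerate}
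\item[\textbullet] the admissible nonsplit part of $\cN_\ell^n$ is cut out
transversely, and so has dimension $n+2m-4\ell$;
\item[\textbullet] each $\cS_y^n$ is cut out transversely in $\R^n\times\cR_y$ by the
invariant part of the equation.
\end{enumerate}
In particular $\cS_y^n$ is an oriented manifold, and $F_y$ is a regular fiber of
$v\colon\cS_y^n\to\R^n$.

\begin{lemma}\label{lem:compact}
Consider a sequence in $\cN^n$ on which $|v|$ and $\|\Phi\|$ are bounded. A
subsequence has constant level $\ell$ and converges to a point of $\cN^n_{\ell'}$,
with $\ell'\ge\ell$, in the following sense. The parameters $(b,v)$ converge, the
spinors are uniformly bounded, and after bundle isomorphisms the configurations
converge locally uniformly off a finite set. If $\ell'=\ell$, or if the sequence is
split, then the convergence is in $L^5_1$ on all of $X$.
\end{lemma}

\begin{proof}
The perturbation terms are uniformly bounded, and therefore so is $D_A\Phi$. Put
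$w=(1+|\Phi|^2)^{1/2}$, and pair the weak form of \eqref{eq:weitz} with
$w^{2q}\Phi$, where $q\ge0$. The term $w^{2q}|\mu(\Phi)|^2$ is nonnegative and can be
dropped. This gives
\[
\int w^{2q}\bigl(|\nabla_A\Phi|^2+2q|dw|^2\bigr)
\le C\int w^{2q}\bigl(|\nabla_A\Phi|+q|dw|+w^2\bigr).
\]
Hence $\|d(w^{q+1})\|\le C(q+1)\|w^{q+1}\|$. Moser iteration bounds $\Phi$ in
$L^\infty$, and the curvature equation then bounds $F_A^+$ in $L^\infty$. By
\eqref{eq:cw}, both $\|F_A\|$ and $\ell$ are bounded.

Now Uhlenbeck's argument applies, as in \cite[Section 4.4]{DK90} and \cite{Kro05}.
After passing to a subsequence, the curvature concentrates only at a finite set
$Z$. Every other point has a ball on which there are Coulomb gauges with $A$ small
in $L^4$ \cite{Uhl82}. The equations $d^*A=0$ and $d^+A+(A\wedge A)^+=F_A^+$ give
interior bounds in $L^3_1$, and then in $L^5_1$. The Dirac equation gives the same
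bound for $\Phi$. Patching these gauges, we obtain a limit on $X\setminus Z$, with
locally uniform and locally weak $L^5_1$ convergence.

The limit connection has finite energy. By \cite{Uhl85} it extends, after a change
of gauge, to an $L^2_1$ connection near each point of $Z$. Its self-dual curvature
is bounded, so the same estimates make it $L^5_1$ in Coulomb gauge. The limit spinor
is bounded and has bounded $D_A\Phi$. Points have zero capacity, so it also extends
in $L^5_1$. The new bundle has $c_1=x$.

Consider a map $\gamma$ in a probe. Since each $\gamma(\cdot,s)$ is an embedding,
$\gamma^{-1}(Z)$ is one-dimensional. Thus the path $\gamma(p,\cdot)$ misses $Z$ for
almost every $p$. It follows that the perturbation terms converge almost everywhere
and boundedly, hence in $L^5$. So the limit solves the same equation, and $F_A^+$
converges in $L^2$.

By \eqref{eq:cw} and lower semicontinuity of the energy, the new level satisfies
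$\ell'\ge\ell$. Equality forces $Z=\emptyset$, and then the elliptic estimates give
$L^5_1$ convergence. For split connections the estimates are linear, and $Z$ is
always empty.
\end{proof}

We give $\cN^n$ the topology of this convergence. It is the Uhlenbeck topology with
the positions of the bubbles forgotten. To see that it is metrizable, use $b$, $v$
and the functions $\int_O\theta(b,p,\xi(p))\,dp$. Here $\theta$ runs through a
countable dense set of compactly supported $U(2)$-invariant functions for each
probe. These are continuous under the convergence above. They also separate points,
because the holonomies and transported spinors at one point determine a
configuration up to isomorphism. By Lemma \ref{lem:compact}, these functions and
$\|\Phi\|$ induce exactly the stated convergence.

Thus $\cN^n$ is locally compact and metrizable, the map $(v,\|\Phi\|)$ is proper,
and the circle acts continuously. Each set $\bigcup_{\ell\ge\ell_0}\cN^n_\ell$ is
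closed, and each $\cN_\ell^n$ has its usual topology. The admissible points form an
open set, because the vanishing of $\Phi_i$ passes to limits, and so does the
existence of a nonzero parallel projection that kills $\Phi$. In this open set, the
fixed points form a closed subset that is homeomorphic to $\bigsqcup_y\cS^n_y$.

\subsection{The fixed sets}

\begin{lemma}\label{lem:class}
Each $F_y$ is compact, and only finitely many are nonempty.
\begin{enumerate}
\item If $SW_{K_1-2y}\cup SW_{K_2+2y}=0$, then $[F_y]=0$ in $H_*(\cR_y)$.
\item $F_0$ is finite, and its signed count is
$\pm\langle SW_{K_1}\cup SW_{K_2},[B]\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gap}, $F_y$ is empty unless $|y|\le C_0\sqrt r$. For such $y$,
deform the equation on $\cR_y$ by turning off $P_0$ and adding small generic
self-dual forms to the two Seiberg--Witten equations. All solutions during the
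deformation are split near-solutions. By Lemma \ref{lem:gap} their spinors are
bounded in $L^2$, and neither spinor can vanish in a limit. The abelian estimates of
Lemma \ref{lem:compact} show that a generic deformation gives a compact oriented
cobordism in $\cR_y$. Its ends are $F_y$ and the transverse fiber product
$\cM_{K_1-2y}\times_B\cM_{K_2+2y}$. By the choice of $r$, both factors are in the
constant chamber.

The cohomology of $\cR_y$ is spanned by the classes $\beta U_1^iU_2^j$ with
$\beta\in H^*(B)$. Let $\pi_1,\pi_2$ be the projections of the two moduli spaces to
$B$. On the fiber product, such a class has value
\[
\pm\int_B\beta\cup(\pi_1)_*U_1^i\cup(\pi_2)_*U_2^j .
\]
This vanishes unless both pushforwards have degree one and $\beta$ has degree zero.
Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:fill}
If a class in $H_*(F_y)$ vanishes in $H_*(\cR_y)$, then it vanishes in
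$H_*(\cS_y^n)$ for all large $n$.
\end{lemma}

\begin{proof}
A null-homology is carried by a map $e\colon(Y,Y_0)\to(\cR_y,F_y)$ from a pair of
finite complexes. It suffices to extend $e|_{Y_0}$ to a map $Y\to\cS_y^n$.

By Lemma \ref{lem:span} and compactness, there is a finite list $P_1,\dots,P_N$
whose values span the invariant target fiber at every point, for every
configuration near $e(Y)$. Let $O_j$ be the ball used by $P_j$, and put
$\mathcal E=\bigoplus_{j\le N}L^5(O_j;\R)$. Consider the auxiliary equation
\[
\fF(z)+P_0(z)+\sum_{j\le N}\varphi_jP_j(z)=0,
\qquad z\in\cR_y,\quad\varphi\in\mathcal E .
\]
For $z$ near $e(Y)$, its derivative in $\varphi$ is onto and its derivative in $z$
is Fredholm. Its solutions form a Banach manifold $\widehat\cS$ with a Fredholm
projection $q\colon\widehat\cS\to\mathcal E$.

For each $z$, solve for $\varphi$ pointwise on $X$, taking the solution of least
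norm. This solution is gauge invariant, is continuous in $z$, and vanishes for
$z\in F_y$. It gives a lift $\widehat e\colon Y\to\widehat\cS$ with
$q\widehat e=0$ on $Y_0$.

Let $\mathcal E_0\subset\mathcal E$ be the dense subspace spanned by our chosen
smooth multipliers. Choose a finite dimensional $V\subset\mathcal E_0$ that is
transverse to $q$ along the compact set $\widehat e(Y)$. Near this set,
$\widehat\cS\to\mathcal E/V$ is a submersion. Using a partition of unity,
approximate $q\widehat e$ uniformly by a map $\psi$ that vanishes on $Y_0$ and takes
values in a finite dimensional subspace of $\mathcal E_0$. If the approximation is
close enough, the implicit function theorem deforms $\widehat e$, relative to
$Y_0$, to a map $e'$ with $qe'\equiv\psi$ modulo $V$.

Now $qe'$ takes values in a finite dimensional subspace of $\mathcal E_0$. Our list
of perturbations is closed under the multipliers. So all the perturbations used by
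$e'$ are combinations of $P_1,\dots,P_n$ for some $n$, and $e'$ gives the required
map.
\end{proof}

\section{Proof of the main theorem}

We can now prove the quadratic relation.

\begin{theorem}\label{thm:exchange}
Let $\X\to B$ be a flat family over a surface. Let $K_1,K_2$ be characteristic
elements with
\[
d(K_1)=d(K_2)=-1,\qquad (K_1-K_2)^2\le-12 .
\]
Suppose that $SW_{K'}\cup SW_{K''}=0$ whenever $K'+K''=K_1+K_2$ and
$\{K',K''\}\ne\{K_1,K_2\}$. Then $SW_{K_1}\cup SW_{K_2}=0$.
\end{theorem}

\begin{proof}
We have $\delta^2\le-3$. Let $q\ge1$ be the divisibility of $\delta$, so that also
$\delta^2\le-q^2$. By unimodularity there is an $x$ with
$x\cdot\delta=-\max(q,2)$. Then $m\ge1$, and by \eqref{eq:level},
\[
\ell(\delta)=\delta^2+\max(q,2)<0 .
\]
We use the construction of Section \ref{sec:monopoles} with this $x$. The type
$y=\delta$, which corresponds to the interchanged pair $(K_2,K_1)$, does not occur.
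So the hypothesis and Lemma \ref{lem:class} give $[F_y]=0$ in $H_*(\cR_y)$ for every
type $y\ne0$.

Let $N$ be the signed count of $F_0$. We must show that $N=0$, so we may assume
that there is a point $z_0\in F_0$. Since $\cR_0$ is connected, Lemma
\ref{lem:fill} gives an $n\ge1$ such that
\begin{equation}\label{eq:classes}
[F_0]=N[z_0]\ \text{ in }H_0(\cS_0^n),\qquad
[F_y]=0\ \text{ in }H_*(\cS_y^n)\quad(y\ne0).
\end{equation}

Let $\cQ$ be the quotient of the admissible part of $\cN^n$ by the circle. It is
locally compact, and it contains the closed subset $\cS=\bigsqcup_y\cS_y^n$. Put
$\cQ^*=\cQ\setminus\cS$, and let $u\in H^2(\cQ^*)$ be the Euler class of the circle
bundle over it. We use sheaf cohomology for these spaces.

The level zero part of $\cQ^*$ is open, and it is an oriented manifold of dimension
$D=n+2m-1$. By \eqref{eq:index}, its complement has a finite filtration by closed
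sets whose strata are manifolds of dimension at most $D-4$. The compactly supported
cohomology of the complement therefore vanishes above degree $D-4$. Hence
integration over the level zero part defines a map $\int\colon H_c^D(\cQ^*)\to\Q$.
Using the exact sequence
\[
H^n_c(\cQ)\longrightarrow H_c^n(\cS)\stackrel{\partial}{\longrightarrow}
H_c^{n+1}(\cQ^*),
\]
define
\[
\operatorname{Res}\colon H_c^n(\cS)\to\Q,\qquad
\operatorname{Res}(\alpha)=\int u^{m-1}\cup\partial\alpha .
\]
This functional vanishes on classes that come from $H^n_c(\cQ)$.

Let $V'\subset\R^n$ be an open ball about $0$, so small that the total perturbation
has sup norm less than $1$ for $v\in V'$. Let $\cQ'\subset\cQ$ be the open set where
$v\in V'$ and $\|\Phi\|^2<\Lambda r$. Lemma \ref{lem:gap}(2) and Lemma
\ref{lem:compact} show that $v\colon\cQ'\to V'$ is proper. Pull back the generator
of $H^n_c(V')$ and extend by zero, to obtain $\tau\in H^n_c(\cQ)$.

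By Lemma \ref{lem:gap}(1), $\cQ'$ contains every fixed point with $v\in V'$. So the
restriction of $\tau$ to the manifold $\cS_y^n$ is the Poincar\'e dual of its
regular fiber $F_y$. By \eqref{eq:classes},
\begin{equation}\label{eq:res}
0=\operatorname{Res}(\tau|_{\cS})=\pm N\operatorname{Res}(\mathrm{PD}[z_0]).
\end{equation}

It remains to compute the last residue. The point $z_0$ has level zero, so it has a
neighborhood in $\cN^n$ that contains no other level. It is a regular isolated point
of $F_0$. Hence the invariant part of the linearized equation at $z_0$, with $v$
held fixed, is an isomorphism. The remaining part consists of the off-diagonal
components of the connection and the spinors, on which the circle has weights
$\pm1$. Choose complex structures so that all these weights are $1$. By
\eqref{eq:index}, this part has complex index $m$. The equivariant Kuranishi model
is therefore a neighborhood of the origin in
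\[
\{(v,\zeta)\in\R^n\times\C^{m+a}:\kappa(v,\zeta)=0\in\C^a\}
\]
for some $a\ge0$. Here $\kappa$ is equivariant, and it is transverse to zero where
$\zeta\ne0$. The determinant line is oriented across $z_0$, so the orientation of
this model agrees with ours up to one overall sign.

For a small ball $V''$ and a small $\varepsilon$, the map $(v,|\zeta|)$ is a proper
map from a neighborhood of $z_0$ in $\cQ$ to $V''\times[0,\varepsilon)$. By
naturality, $\partial\,\mathrm{PD}[z_0]$ is, up to sign, the pullback of the
generator of $H_c^{n+1}(V''\times(0,\varepsilon))$. A regular fiber is the zero set
of a transverse section of $\mathcal O(1)^{\oplus a}$ over $\CP^{m+a-1}$. Thus
\[
\operatorname{Res}(\mathrm{PD}[z_0])=\pm\int_{\CP^{m+a-1}}u^{m-1}u^a=\pm1,
\]
and \eqref{eq:res} gives $N=0$.
\end{proof}

To apply the relation, we move the support of a diffeomorphism into general
position.

\begin{lemma}\label{lem:generic}
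Suppose that $X$ is indefinite. Let $S\subset H^2(X;\Z)$ be finite, let $K\ne0$, and
put $\Delta=\{s-s':s,s'\in S\cup\{0\}\}$. There are isometries
$\phi_1,\phi_2,\dots$ of $H^2(X;\Z)$ such that:
\begin{enumerate}
\item $|\phi_iK\cdot\phi_jK|\ge K^2+6$ for $i\ne j$;
\item a finite sum $\sum\phi_iw_i$ with $w_i\in\Delta$ vanishes only if every
$w_i=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the isometries in order. Each new $\phi$ must avoid finitely many equations
of two kinds: $\phi w=w'$ with $w\ne0$, and $\phi K\cdot w'=t$ with $w'\ne0$. Since
$b_2\ge3$, the connected group $SO(H^2(X;\C))$ acts irreducibly on $H^2(X;\C)$. So
each equation defines a proper closed subvariety of this group. The integral
isometries are Zariski dense by Borel's density theorem \cite{Bor60}, so one of them
avoids all these subvarieties.
\end{proof}

We write $\bar g$ for the image of $g\in\T$ in the abelian group $\T/\T_2$.

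\begin{theorem}\label{thm:general}
Let $X$ be indefinite, with $b_2^+\ge2$ even. We make the following assumptions:
\begin{enumerate}
\item[1)] every isometry of $H^2(X;\Z)$ is induced by a diffeomorphism;
\item[2)] there are $f\in\T(X)$ and $K\ne0$ with $d(K)=-1$ and $SW_K(f)\ne0$.
\end{enumerate}
Then $f$ has conjugates $f_1,f_2,\dots$ with the following property. Suppose that
\[
\prod_\nu[g_\nu,g'_\nu]=1\ \text{ in }\T,\qquad
\sum_\nu\bar g_\nu\wedge\bar g'_\nu=\sum_{i<j}n_{ij}\,\bar f_i\wedge\bar f_j
\ \text{ in }\Lambda^2(\T/\T_2),
\]
where the sums and the product are finite. Then all $n_{ij}$ vanish. In particular,
no two of the $f_i$ commute.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:generic} to $S=S(f)$. Realize $\phi_i$ by a diffeomorphism
$\psi_i$, and put $f_i=\psi_if\psi_i^{-1}$. By Proposition \ref{prop:support} we
have $S(f_i)=\phi_iS$ and $\pm K\in S$.

Choose diffeomorphisms that represent the $g_\nu$ and $g_\nu'$. The product of
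their commutators lies in the identity component of $\mathrm{Diff}(X)$, which is a
perfect group by Thurston's theorem \cite{Thu74}. After appending commutators from
this component, the relation holds in $\mathrm{Diff}(X)$ itself. It then defines a
flat family over a closed oriented surface $B$. The appended diffeomorphisms have
zero invariants. The formula for cup products on a surface therefore gives
\begin{equation}\label{eq:cup}
\langle SW_{K'}\cup SW_{K''},[B]\rangle
=\sum_{k<l}n_{kl}\bigl(SW_{K'}(f_k)SW_{K''}(f_l)-SW_{K'}(f_l)SW_{K''}(f_k)\bigr)
\end{equation}
for all $K',K''$, with a suitable orientation of $B$.

Fix $i<j$. Put $K_1=\phi_iK$ and $K_2=\pm\phi_jK$, with the sign chosen so that
$K_1\cdot K_2\ge K^2+6$. Then $(K_1-K_2)^2\le-12$.

Suppose that $K'+K''=K_1+K_2$ and that $SW_{K'}(f_k)SW_{K''}(f_l)\ne0$ for some
$k\ne l$. Then $K'\in\phi_kS$ and $K''\in\phi_lS$. Since $K\ne0$, Lemma
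\ref{lem:generic}(2) forces $(k,K',l,K'')$ to be $(i,K_1,j,K_2)$ or
$(j,K_2,i,K_1)$. By \eqref{eq:cup}, the hypothesis of Theorem \ref{thm:exchange}
holds, and its conclusion reads
\[
n_{ij}\,SW_{K_1}(f_i)\,SW_{K_2}(f_j)=0 .
\]
Both invariants are nonzero, so $n_{ij}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We check the assumptions of Theorem \ref{thm:general}. Each manifold in the list is
the connected sum of $S^2\times S^2$ and a closed simply connected indefinite
manifold. For such a sum, assumption 1) is Wall's theorem \cite{Wal64}.

In case (1), Baraglia and Tomlin \cite{BT25} prove for every $n\ge10$ that the
constant chamber homomorphism $SW_K\colon\T(X)\to\Z$ is nonzero for infinitely many
$K$ with $d(K)=-1$. This gives assumption 2). For $n=10$ we may instead use the
diffeomorphism of \cite{Qiu24}. Its invariant for small perturbations is nonzero at
a class with $K\ne0$ and $K^2=0$. Such a class has nonzero projection to every
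maximal positive subspace, so small perturbations lie in the constant chamber.

In case (2), let $K$ be the given class on $M$, extended by zero over
$S^2\times S^2$. Then $b_2^+(X)\ge4$ is even and $d(K)=-1$ on $X$. Let $g$ be the
connected sum of $\mathrm{id}_M$ with the product of two reflections, which acts by
$-1$ on $H^2(S^2\times S^2)$. The mod $2$ families invariant is a homomorphism on
the group of all diffeomorphisms that fix a given spin$^c$ structure. By
Baraglia--Konno \cite{BK20}, its value on $g$ is $SW(M,K')$ mod $2$, for every class
$K'$ of formal dimension $0$ on $M$.

The orbit of $K$ under the isometries of $H^2(M;\Z)$ is infinite, again by Borel
density, and $M$ has finitely many basic classes. So there is an isometry $\phi$
with $SW(M,\phi K)=0$. Realize $\phi\oplus1$ by a diffeomorphism $\psi$ of $X$. Then
$f=g\psi^{-1}g^{-1}\psi$ lies in $\T(X)$, and
\[
SW_K(f)\equiv SW(M,K)+SW(M,\phi K)\equiv1\pmod 2 .
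\]

In case (3), let $M$ be the result of knot surgery with the trefoil along a fiber of
an elliptic $K3$ surface. It has invariant $\pm1$ at twice the fiber class
\cite{FS98}, and $M\#(S^2\times S^2)$ is diffeomorphic to $K3\#(S^2\times S^2)$
\cite{Bay18}. So this case follows from case (2).
\end{proof}

\section{The order and independence of the commutators}

The previous section shows that each $[f_i,f_j]$ is an exotic diffeomorphism. We now
show that these commutators have infinite order and are independent. This proves
Theorem \ref{thm:rank}.

\begin{theorem}
Under the assumptions of Theorem \ref{thm:general}, the commutators $[f_i,f_j]$,
$i<j$, are linearly independent in $\T_2/\T_3$.
\end{theorem}

\begin{proof}
Suppose that a finite product $\prod_{i<j}[f_i,f_j]^{n_{ij}}$ lies in $\T_3$. Then
there is a relation
\[
\prod_{i<j}[f_i,f_j]^{n_{ij}}\prod_\nu[g_\nu,g_\nu']=1
\]
in which, for each $\nu$, one of $g_\nu,g_\nu'$ lies in $\T_2$. The second product
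contributes zero to $\Lambda^2(\T/\T_2)$. So Theorem \ref{thm:general} gives
$n_{ij}=0$.
\end{proof}

\begin{corollary}
Let $X$ be one of the manifolds in Theorem \ref{thm:main}.
\begin{enumerate}
\item $X$ has exotic diffeomorphisms of infinite order that lie in the kernel of
every homomorphism from $\T(X)$ to an abelian group.
\item The commutator subgroup of $\T(X)$ is not finitely generated.
\item $\T(X)$ has no abelian subgroup of finite index.
\item For $i\ne j$, no nonzero powers of $f_i$ and $f_j$ have representatives with
disjoint supports.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take the commutators $[f_i,f_j]$. For (2), the abelian quotient
$\T_2/\T_3$ has infinite rank. Finally,
$[f_i^a,f_j^b]\equiv[f_i,f_j]^{ab}$ modulo $\T_3$. So nonzero powers of $f_i$ and
$f_j$ never commute, which proves (3) and (4).
\end{proof}

\end{document}
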